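\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Exact Independence of Rare Events and Bernoulli Generators Tangent to the Identity for Hyperbolic Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
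\maketitle

\begin{abstract}
We prove that near a typical point the orbits of a hyperbolic dynamical system are described, at all times and all small scales, by one exactly independent sequence. Let $\mu$ be any mixing hyperbolic SRB measure of a $C^2$ diffeomorphism $f$. For almost every $z$ there is a map $\Psi$ of the phase space, tangent to the identity at $z$, such that the variables $\Psi\circ f^n$, $n\in\Z$, are independent and generate the $\sigma$-algebra. The order of tangency $\eps(r)$ is attainable if and only if $\log\eps(d(\cdot,z))$ is integrable. No rate of mixing is assumed. The main tool is a form of Ornstein's theorem that controls the isomorphism at infinitely many scales. We also give applications to attractors and billiards.
\end{abstract}

\tableofcontents

\section{Introduction}

Two classical statements express the idea that a chaotic system imitates independent trials. The first is the Poisson law, studied for hyperbolic systems since the work of Pitskel \cite{Pi}. It says that the visits to a ball $B_r(z)$ during a time of order $1/\mu(B_r(z))$ become independent as $r\to0$. It governs both the escape through a small hole and the extreme values of the distance to $z$. This statement is geometric, but it is approximate, and its time window contains only a bounded mean number of visits.

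The second statement is the Bernoulli property \cite{Or,Pe,Le,CH}: the system is isomorphic to a sequence of independent trials. It is exact and concerns all times, but the isomorphism is merely measurable and carries no information about balls.

In this paper we show that both statements are parts of a single one. The main result (Theorem \ref{thm1}) provides, for almost every $z$, a countably valued map $\Psi$ of the phase space into itself such that $(\Psi\circ f^n)_{n\in\Z}$ is an i.i.d.\ sequence which generates the $\sigma$-algebra, and
\begin{equation}\label{eq:intro}
d(\Psi(x),x)\le\eps(d(x,z))\quad\text{outside a set of density zero at }z.
\end{equation}
The function $\eps$ may be prescribed in advance, and such a map exists if and only if
\begin{equation}\label{eq:test}
\int\log\frac1{\eps(d(x,z))}\,d\mu(x)<\infty .
\end{equation}
For instance, $\eps(r)=\exp(-r^{-a})$ is attainable when $a$ is smaller than the dimension of $\mu$, and is not attainable when $a$ is larger. In particular, small balls can be altered on sets of negligible relative measure so that their visits become exactly independent.

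This goes beyond the earlier results in the following ways.
\begin{enumerate}
\item The theorems of \cite{CC,HW,PS,DFL,BS,BS2} approximate the distribution of visits on the time interval $[0,T/\mu(B_r(z))]$. Here the approximation is pathwise, takes place on the original probability space and covers the whole orbit. One independent sequence serves all radii.
\item The spatio-temporal Poisson laws of \cite{PS2} describe positions in $B_r(z)$ on the scale $r$. Criterion \eqref{eq:test} identifies the finest scale on which independence persists.
\item The known Poisson laws for Young towers \cite{Y1,Y2} use a rate of mixing or a tail estimate, together with conditions on coronas (thin annuli). For example, Bunimovich and Su \cite{BS} assume polynomial tails and a first return structure with good properties. We need only an integrable return time, which need not be a first return time. As a result, every mixing hyperbolic SRB measure of a $C^2$ diffeomorphism is covered, in any dimension.
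\item The theorems of Sinai and Ornstein, in their perturbative and residual forms \cite{Or,Th,BR,BKS}, control a finite partition up to a small absolute error. Theorem \ref{thm2} controls infinitely many shrinking sets up to a vanishing relative error.
\end{enumerate}
On the other hand, unlike \cite{CC,HW,BS}, we obtain no convergence rates.

The proof has two parts. We first show that a visit to a very small cell near $z$ is almost independent of the entire past and future record of visits to nearby cells. This is an infinite time version of the dependence term in the Chen--Stein method \cite{AGG}, and it gives a joining with an independent sequence. We then turn this joining into an isomorphism, by the category method of Burton and Rothstein \cite{BR}. An approximation by isomorphisms always loses control over some band of scales. The new point is to average over many disjoint bands, so that the loss at each scale becomes negligible.

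Section \ref{sec:def} contains the definitions and the main results. Section \ref{sec:coup} presents two coupling lemmas. Theorem \ref{thm1} is proved in Section \ref{sec:p1}, using Theorem \ref{thm2}, whose proof is in Section \ref{sec:p2}. Applications are given in Section \ref{sec:app}.

\section{Definitions and Main Results}\label{sec:def}

The following notation is used throughout.
\begin{enumerate}
\item $(\M,d)$ is a compact Riemannian manifold of dimension $D$, possibly with boundary. If $\M$ is disconnected, the distance between different components is a large constant. $B_r(z)$ is the open ball.
\item $f:\M\to\M$ is measurable, invertible mod $0$, and preserves a Borel probability $\mu$ with $\mu(\partial\M)=0$. Its entropy is $h_\mu(f)$.
\item $H(\cdot)$ is the Shannon entropy of a random variable. For $p\in[0,1]$ we put $H(p)=-p\log p-(1-p)\log(1-p)$.
\item A \emph{joining} of two systems is an invariant measure on their product with the given marginals. It need not be ergodic.
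\item $C$ denotes constants that may depend on the system and on the point $z$.
\end{enumerate}

\begin{definition}[Independent maps and Bernoulli generators]
A measurable map $\Psi:\M\to\M$ is \emph{independent} if the random variables $\Psi\circ f^n$, $n\in\Z$, are mutually independent on $(\M,\mu)$. It is a \emph{Bernoulli generator} if, in addition, it takes countably many values and these variables generate the Borel $\sigma$-algebra mod $0$.
\end{definition}

\begin{definition}[Tangency to the identity]
A \emph{gauge} is a nondecreasing function $\eps:(0,\infty)\to(0,1]$. Given $z$ and $\Psi$, let
\[E(\Psi):=\{x\ne z:\ d(\Psi(x),x)>\eps(d(x,z))\}.\]
We call $\Psi$ \emph{$\eps$-tangent to the identity at $z$} if
\[\mu\big(E(\Psi)\cap(B_r(z)\cup\Psi^{-1}B_r(z))\big)=o\big(\mu(B_r(z))\big)\quad\text{as }r\to0 .\]
\end{definition}

\begin{definition}[Hyperbolic towers]\label{def:tower}
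Let $\mathcal A$ be a countable alphabet, $\sigma$ the shift on $\mathcal A^\Z$, and $\mathbf m$ an ergodic $\sigma$-invariant probability. Let $R:\mathcal A\to\{1,2,\dots\}$ satisfy $\bar R:=\int R(\omega_0)\,d\mathbf m<\infty$. On
\[\Delta:=\{(\omega,l):0\le l<R(\omega_0)\}\]
define $F(\omega,l):=(\omega,l+1)$, where $(\omega,R(\omega_0))$ is identified with $(\sigma\omega,0)$. The map $F$ preserves $\nu:=(\mathbf m\times\text{counting measure})/\bar R$. A \emph{cylinder of order $k$} is a subset of $\Delta$ obtained by fixing $l$ and $\omega_{-k},\dots,\omega_k$.

We say that $(f,\mu)$ is \emph{modelled by a hyperbolic tower} if there are such data, a measurable map $\pi:\Delta\to\M$ with $\pi_*\nu=\mu$ and $\pi\circ F=f\circ\pi$ a.e., and constants $C_0\ge1$, $\theta\in(0,1)$ with the following properties.
\begin{enumerate}
\item Contraction: $\diam\pi(Z)\le C_0\theta^k$ for each cylinder $Z$ of order $k$.
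\item Bounded distortion: the conditional probability $g(a|\omega_1\omega_2\dots)$ of $\{\omega_0=a\}$ has a positive version whose logarithm changes by at most $C_0\theta^k$ when $a,\omega_1,\dots,\omega_k$ are kept fixed, $k\ge0$.
\end{enumerate}
\end{definition}

This is the symbolic form of Young's structure, with contraction measured by the number of returns, as in \cite{MV}. The map $\pi$ need not be injective.

\begin{assumption}[Standing assumptions]\label{ass}\
\begin{enumerate}
\item $(f,\mu)$ is mixing, has finite entropy, and is modelled by a hyperbolic tower.
\item $\mu\ll\int\gamma_*\Leb\,d\eta(\gamma)$, where $\eta$ is a finite measure on a measurable family of curves $\gamma:[0,1]\to\M$ with Lipschitz nonvanishing derivatives.
\end{enumerate}
\end{assumption}

The second condition is a weak form of the SRB property. It holds whenever $\mu\ll\Leb_\M$.

\begin{theorem}[Bernoulli generators tangent to the identity]\label{thm1}
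Suppose that Assumption \ref{ass} holds, as it does for every mixing hyperbolic SRB measure of a $C^2$ diffeomorphism of a closed manifold. Let $\eps$ be a gauge. Then for $\mu$-almost every $z$ the following are equivalent.
\begin{enumerate}
\item The integral \eqref{eq:test} is finite.
\item There is a Bernoulli generator $\Psi$ which is $\eps$-tangent to the identity at $z$ and satisfies
\begin{equation}\label{eq:balls}
\mu\big(B_r(z)\,\triangle\,\Psi^{-1}B_r(z)\big)=o\big(\mu(B_r(z))\big)\quad\text{as }r\to0 .
\end{equation}
\item There is an independent map $\Psi$ with $\mu(E(\Psi)\cap B_r(z))=o(\mu(B_r(z)))$.
\end{enumerate}
\end{theorem}

The second result is purely measure-theoretic.

\begin{definition}[Errors at small scales]
Let $(\Omega,T,\mu)$ and $(\Omega',T',\mu')$ be invertible systems, and let $X$, $X'$ be measurable functions on them with values in $\{0,1,2,\dots\}$. For $I\ge1$ and a joining $\lambda$ put
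\[P_I:=\mu(X\ge I)+\mu'(X'\ge I),\qquad e_I(\lambda):=\lambda\big(X\ne X',\ \max(X,X')\ge I\big).\]
Thus $e_I(\lambda)\le P_I$.
\end{definition}

\begin{theorem}[Isomorphisms controlled at all scales]\label{thm2}
Let the two systems be Bernoulli, with the same finite positive entropy. Suppose that $H(X)$ and $H(X')$ are finite and that $P_I>0$ for all $I$. If some joining $\lambda_0$ satisfies $e_I(\lambda_0)=o(P_I)$ as $I\to\infty$, then there is an isomorphism whose graph $\lambda$ satisfies $e_I(\lambda)=o(P_I)$.
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item A hyperbolic measure of a $C^2$ diffeomorphism has an almost everywhere constant pointwise dimension $\dim_H\mu$ \cite{BPS}. For $\eps(r)=\exp(-r^{-a})$ the integral \eqref{eq:test} is $\int d(x,z)^{-a}d\mu(x)$. It converges for $a<\dim_H\mu$ and diverges for $a>\dim_H\mu$.
\item The conclusion is strictly stronger than the Poisson law. Certain products of an Anosov map with a rotation obey the Poisson law \cite{Au}. However, an i.i.d.\ factor is independent of every factor of zero entropy. Hence for an independent $\Psi$ the set $\Psi^{-1}B_r(z)$ is equidistributed over the rotation, and \eqref{eq:balls} fails.
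\item For the same reason mixing cannot be omitted. An ergodic hyperbolic SRB measure that is not mixing has a finite cyclic factor \cite{Le}, and a typical small ball lies almost entirely in one cyclic class. The theorem then applies to a power of $f$ on each class.
\item The map $\Psi$ depends on $z$. It is only measurable, and we obtain it by a category argument.
\end{enumerate}
\end{remark}

\begin{corollary}[Exact independence of visits]\label{cor1}
Under Assumption \ref{ass}, for almost every $z$ there are sets $A_r$, increasing in $r$, such that for each $r$ the events $f^{-n}A_r$, $n\in\Z$, are mutually independent, and $\mu(A_r\triangle B_r(z))=o(\mu(B_r(z)))$. Moreover, the following holds as $r\to0$.
\begin{enumerate}
\item Along almost every infinite orbit, the number of times at which exactly one of $A_r$, $B_r(z)$ is visited is a fraction $o(1)$ of the number of visits to $B_r(z)$.
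\item For each $T>0$, the total variation distance between $(1_{B_r(z)}\circ f^n)_{0\le n\le T/\mu(B_r(z))}$ and independent trials with success probability $\mu(B_r(z))$ tends to zero. In particular, the functional Poisson law holds.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm1} with $\eps\equiv1$ and put $A_r:=\Psi^{-1}B_r(z)$. The first item follows from the ergodic theorem. For the second, the probability of visiting $A_r\triangle B_r(z)$ in the given time is $o(1)$. Changing the success probability from $\mu(A_r)$ to $\mu(B_r(z))$ also costs $o(1)$.
\end{proof}

\begin{corollary}[Isomorphisms tangent to the identity]\label{cor2}
Let $f$ and $\tilde f$ satisfy Assumption \ref{ass} on the same space $(\M,\mu)$, with equal entropies, and let $\eps$ be a gauge. For almost every $z$ satisfying \eqref{eq:test} there is an automorphism $\Theta$ of $(\M,\mu)$ with $\Theta\circ f=\tilde f\circ\Theta$ which is $\eps$-tangent to the identity at $z$.
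\end{corollary}

Corollary \ref{cor2} is proved at the end of Section \ref{sec:p1}.

\section{Couplings with Independent Processes}\label{sec:coup}

Both lemmas of this section use the sequential coupling that is familiar from Ornstein's theory and from the work of Marton \cite{Ma}.

Let $(\Omega,T,\mu)$ be an invertible system, and let $c_1,c_2,\dots$ be disjoint sets with $p_i:=\mu(c_i)$ and $\sum p_i<1$. Put $X:=i$ on $c_i$ and $X:=0$ elsewhere. Let $\mathcal H_i$ be the $\sigma$-algebra generated by the sets $T^{-n}c_i$ with $n<0$ and by the sets $T^{-n}c_{i'}$ with $i'>i$, $n\in\Z$. Define
\begin{equation}\label{eq:kappa}
\kappa_i:=\|\mu(c_i|\mathcal H_i)-p_i\|_{L^1}=2\sup_{W\in\mathcal H_i}|\mu(c_i\cap W)-p_i\mu(W)| .
\end{equation}

\begin{lemma}[Removing the dependence]\label{lem:flip}
There is a joining of $\Omega$ with an i.i.d.\ process $(X'_n)$, with values in $\{0,1,\dots\}$ and with a law depending only on $(p_i)$, such that $\PP(X'_0=0)>0$, $H(X'_0)\le\sum_iH(p_i)$, and for all $I\ge1$
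\[\PP(X'_0\ge I)\le\sum_{i\ge I}p_i,\qquad \PP\big(X\ne X'_0,\ \max(X,X'_0)\ge I\big)\le\sum_{i\ge I}\kappa_i .\]
\end{lemma}

\begin{proof}
Let $g_i:=\mu(c_i|\mathcal H_i)$ and
\[t_i:=1_{c_i}\frac{(g_i-p_i)^+}{g_i}+1_{\Omega\setminus c_i}\frac{(p_i-g_i)^+}{1-g_i}\in[0,1].\]
Enlarge $\Omega$ by independent variables $V_{i,n}$, uniform on $[0,1]$. Let $U_{i,n}$ be the bit $1_{c_i}\circ T^n$, flipped if $V_{i,n}<t_i\circ T^n$. The probability of a flip is $\EE t_i=\kappa_i$.

Say that $(i',n')$ precedes $(i,n)$ if $i'>i$, or if $i'=i$ and $n'<n$. When $(i',n')$ precedes $(i,0)$, both $1_{c_{i'}}\circ T^{n'}$ and $g_{i'}\circ T^{n'}$ are $\mathcal H_i$-measurable. So $U_{i',n'}$ is measurable with respect to $\mathcal H_i$ and $V_{i',n'}$. Given $\mathcal H_i$ and all the preceding variables $V_{i',n'}$, the probability of $\{U_{i,0}=1\}$ is
\[g_i-(g_i-p_i)^++(p_i-g_i)^+=p_i .\]
By stationarity, each $U_{i,n}$ is independent of the family of its predecessors. Hence all the $U_{i,n}$ are independent, and $\PP(U_{i,n}=1)=p_i$.

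Let $X'_n$ be the largest $i$ with $U_{i,n}=1$, or $0$ if there is none. It is finite by the Borel--Cantelli lemma. If no bit with $i\ge I$ is flipped at time $0$ and $\max(X,X'_0)\ge I$, then $X=X'_0$. The remaining assertions are immediate.
\end{proof}

The next lemma is a form of the relative finite determination of Bernoulli shifts \cite{Th}.

\begin{lemma}[Conditioning on a process of small entropy]\label{lem:fd}
Let $(\Omega,T,\mu)$ be Bernoulli with finite entropy, let $\xi$ be a countably valued function on $\Omega$, and let $\vartheta>0$. There is $h_0>0$ with the following property. If $Z=(Z_n)$ is a countably valued stationary process with $H(Z_0)<h_0$, and $\lambda_1,\lambda_2$ are joinings of $\Omega$ with $Z$, then there is a joining $(x_1,x_2,Z)$ in which $(x_s,Z)$ has law $\lambda_s$ for $s=1,2$, and $\PP(\xi(x_1)\ne\xi(x_2))<\vartheta$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a finite independent generator with distribution $p$, and write $\alpha_n:=\alpha\circ T^n$. Since $\xi$ is approximated in measure by functions of finitely many $\alpha_n$, it suffices to treat $\xi=\alpha$.

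Under $\lambda_1$, let $q_n$ be the conditional law of $\alpha_n$ given $(\alpha_k)_{k<n}$ and the whole process $Z$. The entropy rate of $(\alpha_n,Z_n)$ is at least $H(\alpha)$. By Pinsker's formula it is at most $H(Z_0)+\EE H(q_0)$. The mean relative entropy of $q_0$ with respect to $p$ equals $H(\alpha)-\EE H(q_0)$, so it is at most $H(Z_0)$. Pinsker's inequality gives $\EE\,d_{TV}(q_0,p)\le\sqrt{h_0/2}$.

Using a fresh uniform variable at each time $n$, produce $\tilde\alpha_n$ from $\alpha_n$ by the maximal coupling of $q_n$ and $p$. Given $Z$, $(\alpha_k)_{k<n}$ and the earlier uniform variables, $\tilde\alpha_n$ has law $p$. Thus $\tilde\alpha$ is i.i.d.\ and independent of $Z$, and $\PP(\tilde\alpha_0\ne\alpha_0)\le\sqrt{h_0/2}$.

Do the same for $\lambda_2$. The pair $(\tilde\alpha,Z)$ has the same law in both constructions. In the relatively independent joining over this pair, $\PP(\alpha(x_1)\ne\alpha(x_2))\le\sqrt{2h_0}$.
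\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:p1}

Assumption \ref{ass} is in force in this section. We use freely the Lebesgue differentiation theorem for balls, which holds for every finite Borel measure on $\M$ \cite[2.8--2.9]{Fe}.

\subsection{Properties of the Tower}

The following regenerative representation is known \cite{Zw,Ko}. We recall its short proof.

\begin{lemma}[Independent letters]\label{lem:iid}
The tower can be chosen so that $\mathbf m$ is a product measure which charges every letter.
\end{lemma}

\begin{proof}
Let $\mathbf m^+$ be the law of $(\omega_0,\omega_1,\dots)$. Let $\mathcal D_K$ be the set of probability densities with respect to $\mathbf m^+$ whose logarithm changes by at most $K\theta^k$ when the first $k$ letters are fixed, $k\ge0$. Take $K$ with $K_1:=\theta K+C_0<K$.

If a sequence has density $\psi\in\mathcal D_K$ and its first letter is $a$, then the rest of it has density proportional to $\psi(a\,\cdot)g(a|\cdot)$. This density $\psi_1$ lies in $\mathcal D_{K_1}$. Since $\psi_1\ge e^{-K_1}$, we can write $\psi_1=t+(1-t)\psi_2$ with $\psi_2\in\mathcal D_K$, where $t:=e^{-K_1}(1-K_1/K)$.

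Now generate a sequence with law $\mathbf m^+$ letter by letter, starting from the density $1$. After each letter, reset the density to $1$ with probability $t$, and otherwise continue with $\psi_2$. The words between consecutive resets are i.i.d. The sum of $R$ over a word has mean at most $e^K\bar R/t$.

Take these words as new letters, with this sum as the new return time. Concatenation maps the new tower to $\Delta$ equivariantly, and the image of its measure is ergodic. On the base of the new tower the future has law $\mathbf m^+$. By the ergodic theorem, the image measure therefore agrees with $\nu$ on sets defined by the level and finitely many letters $\omega_0,\dots,\omega_k$. By invariance it equals $\nu$. Contraction persists because words are nonempty.
\end{proof}

From now on the letters are independent. For $y\in\Delta$ let $\zeta_n(y)$ be the pair (current letter, level) of $F^ny$. Then $(\zeta_n)_{n\in\Z}$ is a stationary irreducible Markov chain with period $q:=\gcd R$, and it determines $y$.

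Let $\nu_s$ be $\nu$ conditioned on $l\equiv s\pmod q$, so that $\nu_s\le q\nu$. The measure $\pi_*\nu_s$ is $f^q$-invariant and absolutely continuous with respect to $\mu$. By mixing,
\begin{equation}\label{eq:class}
\pi_*\nu_s=\mu .
\end{equation}
Thus $(f^q,\mu)$ is a factor of a mixing countable Markov shift. Such shifts are Bernoulli, and so are factors and roots of Bernoulli systems \cite{Or}. Hence $(f,\mu)$ is Bernoulli.

For $y=(\omega,l)$ let $t_i(y)$ be the time at which the letter $\omega_i$ starts, that is, $t_0=-l$ and $t_{i+1}=t_i+R(\omega_i)$. The \emph{span} of a cylinder of order $k$ is the interval $[t_{-k},t_{k+1}]$. Let $\mathcal O_L$ be the $\sigma$-algebra generated by $\zeta_n$, $|n|\ge L$.

\begin{lemma}[Two-sided loss of memory]\label{lem:mix}
There is a function $\beta(L)\to0$ such that, for every cylinder $Z$ with span in $[-L/2,L/2]$ and level congruent to $s$ mod $q$,
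\[|\nu(W|Z)-\nu_s(W)|\le\beta(L)\quad\text{for all }W\in\mathcal O_L .\]
\end{lemma}

\begin{proof}
Given $Z$, the letters after it and before it are two independent i.i.d.\ sequences. So $\zeta_L$ and $\zeta_{-L}$ are independent. They are obtained by running the chain and its reversal for at least $L/2-1$ steps from initial laws that do not depend on $Z$. By the convergence theorem for Markov chains, their laws are uniformly close in total variation to the stationary law conditioned on the classes $s+L$ and $s-L$.

By the Markov property, the restriction of $\nu(\cdot|Z)$ to $\mathcal O_L$ is therefore within $o(1)$ of a measure that depends only on $s$ and $L$. The same is true of $\nu_s$. Indeed, $\nu_s$ is an average of $\nu(\cdot|Z)$ over cylinders of order $0$, and those with span not contained in $[-L/2,L/2]$ have total weight $o(1)$.
\end{proof}

\subsection{Coronas}

\begin{lemma}[Balls and coronas]\label{lem:corona}
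For almost every $z$ we have $r^{D+1}\le\mu(B_r(z))\le Cr$ for all small $r$, and
\[\mu\big(B_{r+t}(z)\setminus B_{r-t}(z)\big)=o\big(\mu(B_r(z))\big),\quad\text{where }t=r^{2D+4}.\]
\end{lemma}

\begin{proof}
The lower bound holds for every Borel measure on $\M$, since its upper pointwise dimension is at most $D$ almost everywhere.

Let $\mathcal C_K$ be the set of curves in Assumption \ref{ass} with speed in $[K^{-1},K]$ and acceleration at most $K$. Up to a null set, $\M$ is a countable union of sets $\Lambda$ such that $\mu|_\Lambda\le K\int_{\mathcal C_K}\gamma_*\Leb\,d\eta$ for some $K$. Let $z\notin\partial\M$ be a density point of such a set.

For $\gamma\in\mathcal C_K$ put $u(s):=d(\gamma(s),z)^2$. In normal coordinates at $z$ we have $u''=2|\gamma'|^2+2\langle\gamma,\gamma''\rangle$ almost everywhere. So there is $r_0>0$ such that $u''\ge K^{-2}$ whenever $\gamma(s)\in B_{2r_0}(z)$. Cut $\gamma$ into a bounded number of arcs of length at most $r_0$. On each arc that meets $B_{r_0}(z)$, uniform convexity shows that the $u$-preimage of an interval of length $w$ has measure at most $C\sqrt w$. Hence
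\[\mu(\Lambda\cap B_r(z))\le Cr,\qquad\mu\big(\Lambda\cap B_{r+t}(z)\setminus B_{r-t}(z)\big)\le C\sqrt t=Cr^{D+2}.\]
Since $z$ is a density point, the first estimate gives $\mu(B_r(z))\le Cr$. The second one shows that the corona has measure $o(\mu(B_{r+t}(z)))$, and so also $o(\mu(B_r(z)))$.
\end{proof}

The measure $\mu$ need not be doubling. The next lemma serves as a substitute.

\begin{lemma}[Changing the radii by a constant]\label{lem:double}
Let $\rho_n>0$ and $\rho_n\to0$. For almost every $x$, if $\sum_n\mu(B_{\rho_n}(x))<\infty$, then $\sum_n\mu(B_{b\rho_n}(x))<\infty$ for every $b>0$.
\end{lemma}

\begin{proof}
It suffices to treat a fixed integer $b$. For each $\rho>0$ there is a partition of $\M$ into sets $P$ of diameter less than $\rho$, each lying within distance $b\rho$ of at most $C_b$ others. For any finite measure $\chi$, the inequality $2\chi(P)\chi(P')\le\chi(P)^2+\chi(P')^2$ then gives
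\[\int\chi(B_{b\rho}(x))\,d\chi(x)\le(C_b+1)\sum_P\chi(P)^2\le(C_b+1)\int\chi(B_\rho(x))\,d\chi(x).\]
Let $\chi$ be the restriction of $\mu$ to $\{x:\sum_n\mu(B_{\rho_n}(x))\le K\}$, and sum over $\rho=\rho_n$. We get $\sum_n\chi(B_{b\rho_n}(x))<\infty$ for $\chi$-almost every $x$. At density points of this set, $\chi$ can be replaced by $\mu$. Finally, let $K\to\infty$.
\end{proof}

\subsection{Short Returns}

\begin{lemma}[Recurrences]\label{lem:rec}
Let $s_1\ge s_2\ge\dots\to0$ be positive. For almost every $x$ with $\sum_k\mu(B_{3s_k}(x))<\infty$, we have $d(f^nx,x)\ge s_{|n|}$ for all but finitely many $n\in\Z$.
\end{lemma}

\begin{proof}
Put $k':=\lfloor(k-1)/2\rfloor$. By the upper bound in Lemma \ref{lem:corona}, we may replace $s_k$ by $\max(s_k,C_0\theta^{k'})$. Let $E_k$ be the set of $y=(\omega,l)$ such that $d(\pi(\sigma^k\omega,l'),\pi y)<s_k$ for some $l'<R(\omega_k)$.

Fix a cylinder $Z$ of order $k'$ and a point $x\in\pi(Z)$. If $y\in E_k\cap Z$, then the word $\omega_{k-k'}\dots\omega_{k+k'}$, with a suitable level, defines a cylinder whose image lies in $B_{3s_k}(x)$. The words with this property have total probability at most $\bar R\mu(B_{3s_k}(x))$. This word is independent of $Z$, because $k-k'>k'$. Thus, if $\mathcal Z_k$ is the $\sigma$-algebra generated by the cylinders of order $k'$,
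\[\nu(E_k|\mathcal Z_k)(y)\le\bar R\,\mu(B_{3s_k}(\pi y)).\]

The $\mathcal Z_k$ increase, so the set $G_k:=\{\sum_{i\le k}\nu(E_i|\mathcal Z_i)\le K\}$ belongs to $\mathcal Z_k$. Therefore
\[\sum_k\nu(E_k\cap G_k)=\int\sum_k1_{G_k}\,\nu(E_k|\mathcal Z_k)\,d\nu\le K .\]
As $K$ is arbitrary, almost every $y$ with $\sum_k\mu(B_{3s_k}(\pi y))<\infty$ lies in only finitely many $E_k$.

For $n>0$ we have $F^ny=(\sigma^k\omega,l')$ with $k\le n$, and $k\to\infty$ as $n\to\infty$. So $d(f^n\pi y,\pi y)\ge s_k\ge s_n$ for large $n$. Negative times are treated in the same way, using $\sigma^{-k}$.
\end{proof}

We now fix the gauge $\eps$ and the parameters. For $j,n\ge1$ put
\[m_j:=\Big\lceil\log\frac1{\eps(2^{-j-1})}\Big\rceil+j^2,\qquad\rho_n:=\max\{2^{-j}:j\ge1,\ m_j\ge n\}.\]
Choose integers $A>\bar R$ and $K$ with $\theta^K\le e^{-3}$, and put
\[k_j:=Km_j,\qquad L_j:=4Ak_j,\qquad L_j':=4AL_j .\]

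If $d(x,z)<\rho_n/2$, then
\[1+\log\frac1{\eps(d(x,z))}+\big(\log_2d(x,z)\big)^2\ge n .\]
By Lemmas \ref{lem:corona} and \ref{lem:double}, almost every $z$ satisfying \eqref{eq:test} therefore belongs to
\[G:=\Big\{x:\sum_n\mu(B_{b\rho_n}(x))<\infty\text{ for all }b>0\Big\}.\]

Consider the increasing sequences of sets
\begin{align*}
\Gamma_J&:=\{x\in\M:\ d(f^nx,x)\ge2^{2-j}\text{ whenever }j\ge J\text{ and }0<|n|\le L_j'\},\\
Y_k&:=\{y\in\Delta:\ |t_i(y)|\le A|i|\text{ whenever }|i|\ge k\}.
\end{align*}
Apply Lemma \ref{lem:rec} with $s_n:=4\rho_{\lceil n/(16A^2K)\rceil}$. Note that $s_n\ge2^{2-j}$ for $n\le L_j'$, and that almost no point is periodic. It follows that almost every point of $G$ lies in some $\Gamma_J$. Also, $\nu(Y_k)\to1$ by the law of large numbers. Hence the functions
\[\phi_j:=1_{\M\setminus\Gamma_j}+\frac{d\,\pi_*(\nu|_{\Delta\setminus Y_{k_j}})}{d\mu}\]
decrease in $j$ and tend to zero almost everywhere on $G$.

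Until the proof of the converse implication, we fix a point $z\in G$ which satisfies Lemma \ref{lem:corona}, is a Lebesgue point of every $\phi_j$, and has $\phi_j(z)\to0$. By monotonicity in $j$,
\begin{equation}\label{eq:leb}
\frac1{\mu(B_r(z))}\int_{B_r(z)}\phi_j\,d\mu\to0\quad\text{as }r\to0\text{ and }j\to\infty\text{ jointly.}
\end{equation}
This use of Lebesgue points to exclude short returns to a fixed ball is borrowed from \cite{Sau,PS}.

\subsection{Cells}

Let $u:\M\to\mathbb R$ be measurable. By the Hardy--Littlewood inequality for $u_*\mu$, every interval of length $\ell$ contains a \emph{threshold} $s$ such that
\[\mu(|u-s|\le t)\le8t/\ell\quad\text{for all }t>0 .\]

Choose thresholds $r_j\in[2^{-j},2^{1-j})$ for the function $d(\cdot,z)$, and define the \emph{shells} $S_j:=B_{r_j}(z)\setminus B_{r_{j+1}}(z)$, $j\ge1$. A smooth embedding of $\M$ provides $1$-Lipschitz functions $u_1,\dots,u_N$ with $d(x,y)\le C_1\max_i|u_i(x)-u_i(y)|$. For each $j$, cover the ranges of these functions by consecutive intervals of length $e^{-m_j}/(2C_1)$, and choose a threshold in each interval.

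These thresholds cut $S_j$ into at most $Ce^{Nm_j}$ nonempty pieces, which we call \emph{cells}. Each cell $c\subseteq S_j$ satisfies
\begin{equation}\label{eq:diam}
\diam c\le e^{-m_j}\le e^{-j^2}\eps(d(x,z))\quad\text{for all }x\in c .
\end{equation}
The cells, together with $\{z\}$ and $\M\setminus B_{r_1}(z)$, partition $\M$. Let $\delta(x)$ be the distance from $x$ to the complement of its element of this partition. The function $\delta$ is $1$-Lipschitz.

\begin{lemma}[Entropy and boundaries of cells]\label{lem:cells}
We have
\[\sum_jm_j\mu(S_j)<\infty,\qquad\sum_cH(\mu(c))<\infty,\qquad\int\log^+(1/\delta)\,d\mu<\infty,\]
and
\begin{equation}\label{eq:bdry}
\mu(S_j\cap\{\delta\le t\})\le Ce^{2m_j}t\quad\text{for all }t>0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $z\in G$,
\[\sum_jm_j\mu(S_j)=\sum_{n\ge1}\ \sum_{j:\,m_j\ge n}\mu(S_j)\le\sum_n\mu(B_{2\rho_n}(z))<\infty .\]
In particular $\sum_jj\mu(S_j)<\infty$, so $-\sum_j\mu(S_j)\log\mu(S_j)<\infty$. Dividing $S_j$ into cells adds at most $\mu(S_j)\log(Ce^{Nm_j})$ to the entropy. This gives the second assertion.

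If $x\in S_j$ and $\delta(x)\le t$, then one of the functions $d(\cdot,z),u_1,\dots,u_N$ is within $t$ of a threshold used to define the cells of $S_j$. There are at most $Ce^{m_j}$ such thresholds, and each contributes at most $Ce^{m_j}t$. This proves \eqref{eq:bdry}. Consequently,
\[\int_{S_j}\log^+(1/\delta)\,d\mu\le3m_j\mu(S_j)+C\int_{3m_j}^\infty e^{2m_j-v}\,dv=3m_j\mu(S_j)+Ce^{-m_j},\]
which is summable in $j$. Outside $B_{r_1}(z)$, the set $\{\delta\le t\}$ has measure at most $Ct$.
\end{proof}

\subsection{Dependence on the Entire Record}

Let $\xi_j(x)$ be the cell of $x$ if $x\in B_{r_j}(z)\setminus\{z\}$, and a fixed symbol $*$ otherwise. Let $\mathcal W_j$ be the $\sigma$-algebra generated by $\xi_j\circ f^n$ for \emph{all} $n\ne0$.

\begin{proposition}[One visit against all the others]\label{prop:palm}
There are numbers $\gamma_j\to0$ such that, for every cell $c\subseteq S_j$ and every $W\in\mathcal W_j$,
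\[|\mu(c\cap W)-\mu(c)\mu(W)|\le\gamma_j\mu(c)+\int_c\phi_j\,d\mu+\mu\big(c\cap\{\delta\le C_0e^{-3m_j}\}\big).\]
\end{proposition}

\begin{proof}
Write $k,L,L'$ for $k_j,L_j,L_j'$.

\textbf{Step 1: the distant record is essentially $\mathcal O_L$-measurable.} For $y\in\Delta$ let $i(n)$ be the index with $t_{i(n)}\le n<t_{i(n)+1}$. For $|n|\ge L'$ put $N(n):=|i(n)-i(\pm L)|$, where the sign is that of $n$. Both $N(n)$ and the cylinder of order $N(n)$ containing $F^ny$ are $\mathcal O_L$-measurable. Choose a reference point in the image of each cylinder. This gives $\mathcal O_L$-measurable points $\hat x_n$ with
\[d(\hat x_n,f^n\pi y)\le C_0\theta^{N(n)}.\]
Define
\[\mathcal D:=\{\delta(\hat x_n)>C_0\theta^{N(n)}\text{ for all }|n|\ge L'\}\in\mathcal O_L .\]
On $\mathcal D$ we have $\xi_j(f^n\pi y)=\xi_j(\hat x_n)$ for all $|n|\ge L'$.

Always $|i(\pm L)|\le L$. On $Y_k$ we also have $|i(n)|\ge|n|/A-1$ for $|n|\ge L'$, and hence $N(n)\ge|n|/(2A)$. Since $\delta$ is $1$-Lipschitz and $\mu$ is invariant,
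\[\nu(\mathcal D^c)\le\nu(Y_k^c)+2\sum_{n\ge L'}\mu\big(\delta\le2C_0\theta^{n/(2A)}\big).\]
This tends to zero as $j\to\infty$, because $\log^+(1/\delta)$ is integrable.

\textbf{Step 2: conditioning on a cylinder.} Let
\[Q:=\bigcup_{0<|n|<L'}f^{-n}B_{r_j}(z).\]
By Lemma \ref{lem:cells}, $\mu(Q)\le32A^2K\sum_{j'\ge j}m_{j'}\mu(S_{j'})\to0$.

In the definition of $W$, replace $\xi_j\circ f^n$ by $*$ for $0<|n|<L'$, and by $\xi_j(\hat x_n)$ for $|n|\ge L'$. We obtain $\hat W\in\mathcal O_L$ with
\[\hat W\,\triangle\,\pi^{-1}W\subseteq\mathcal D^c\cup\pi^{-1}Q\pmod 0 .\]
Let $Z$ be a cylinder with span in $[-L/2,L/2]$ and level congruent to $s$. Apply Lemma \ref{lem:mix} to $\hat W$ and to $\mathcal D^c$, and use \eqref{eq:class}. This gives
\begin{align*}
|\nu(\pi^{-1}W|Z)-\nu(\hat W|Z)|&\le\nu(\pi^{-1}Q|Z)+\nu_s(\mathcal D^c)+\beta(L),\\
|\nu(\hat W|Z)-\nu_s(\hat W)|&\le\beta(L),\\
|\nu_s(\hat W)-\mu(W)|&\le\nu_s(\mathcal D^c)+\mu(Q).
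\end{align*}
Therefore
\begin{equation}\label{eq:cyl}
|\nu(\pi^{-1}W|Z)-\mu(W)|\le\nu(\pi^{-1}Q|Z)+\gamma_j,
\end{equation}
where $\gamma_j:=2\beta(L)+2q\nu(\mathcal D^c)+\mu(Q)\to0$.

\textbf{Step 3: filling the cell with cylinders.} Let $c^\circ$ be the union of the cylinders $Z$ of order $k$ with span in $[-L/2,L/2]$ and $\pi(Z)\subseteq c$. Multiplying \eqref{eq:cyl} by $\nu(Z)$ and summing, we get
\[|\mu(c\cap W)-\mu(c)\mu(W)|\le\gamma_j\mu(c)+\mu(c\cap Q)+\nu(\pi^{-1}c\setminus c^\circ).\]
Two points of $B_{r_j}(z)$ are at distance less than $2^{2-j}$, so $c\cap Q\subseteq c\setminus\Gamma_j$. If $y\in Y_k\cap\pi^{-1}c$ and $\delta(\pi y)>C_0\theta^k$, then the cylinder of order $k$ containing $y$ is part of $c^\circ$. Since $\theta^k\le e^{-3m_j}$, the proposition follows from the definition of $\phi_j$.
\end{proof}

\subsection{Conclusion of the Proof of Theorem \ref{thm1}}

The implication (2)$\Rightarrow$(3) is trivial.

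\subsubsection*{Proof that (1) implies (2)}

The system is Bernoulli and $\mu$ has no atoms, so $h_\mu(f)>0$. By Lemma \ref{lem:cells} we can choose $j_0$ such that $\mu(B_{r_{j_0}}(z))<1$ and the cells in $B_{r_{j_0}}(z)$ satisfy $\sum_cH(\mu(c))<h_\mu(f)$.

Enumerate these cells as $c_1,c_2,\dots$ so that $d_i:=\dist(z,c_i)$ is nonincreasing. Then the index of the shell containing $c_i$ is nondecreasing. We use the notation $p_i$, $X$, $\mathcal H_i$, $\kappa_i$ of Section \ref{sec:coup}, and put $V_I:=\bigcup_{i\ge I}c_i$. If $c_I\subseteq S_j$, then by \eqref{eq:diam}
\begin{equation}\label{eq:sandwich}
B_{d_I}(z)\setminus\{z\}\subseteq V_I\subseteq B_{d_I+2e^{-j^2}}(z),\qquad2^{-j-1}\le d_I<2^{1-j}.
\end{equation}
For large $j$ we have $2e^{-j^2}\le d_I^{2D+4}$. By Lemma \ref{lem:corona}, the measures of the three sets in \eqref{eq:sandwich} are asymptotically equal as $I\to\infty$.

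\medskip\noindent\textbf{Claim:} $\sum_{i\ge I}\kappa_i=o(\mu(V_I))$.

Let $c_i\subseteq S_j$ and $W\in\mathcal H_i$. The only generators of $\mathcal H_i$ that may lie outside $\mathcal W_j$ are the sets $c_{i'}$, $i'>i$, at time $0$. Setting their indicators equal to zero gives $W'\in\mathcal W_j$ which agrees with $W$ outside $V_{i+1}$. Thus
\[c_i\cap W=c_i\cap W',\qquad|\mu(W)-\mu(W')|\le\mu(V_{i+1}).\]
Now combine \eqref{eq:kappa}, Proposition \ref{prop:palm} and \eqref{eq:bdry}, and recall that $\phi_j$ decreases in $j$. For $c_I\subseteq S_j$ we get
\[\frac12\sum_{i\ge I}\kappa_i\le\Big(\sup_{j'\ge j}\gamma_{j'}+\mu(V_I)\Big)\mu(V_I)+\int_{V_I}\phi_j\,d\mu+C\sum_{j'\ge j}e^{-m_{j'}} .\]
The first term is $o(\mu(V_I))$. So is the second, by \eqref{eq:leb} and \eqref{eq:sandwich}. The third is $O(e^{-j^2})$, while $\mu(V_I)\ge2^{-(j+1)(D+1)}$. This proves the claim.

\medskip
Let $(X'_n)$ be the process of Lemma \ref{lem:flip}. Its entropy is less than $h_\mu(f)$. Split the symbol $0$ into finitely many auxiliary symbols, choosing their probabilities so that the entropy becomes exactly $h_\mu(f)$. Let $\Omega'$ be the resulting Bernoulli shift. Let $X'$ be its zero coordinate, with the auxiliary symbols read as $0$.

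Choosing the auxiliary symbols independently extends the joining of Lemma \ref{lem:flip} to a joining $\lambda_0$ of $\M$ with $\Omega'$. We have $0<\mu(V_I)\le P_I\le2\mu(V_I)$, and the claim gives $e_I(\lambda_0)=o(P_I)$. By Theorem \ref{thm2} there is an isomorphism $\Phi:\M\to\Omega'$ with
\begin{equation}\label{eq:iso}
\mu\big(X\ne X'\circ\Phi,\ \max(X,X'\circ\Phi)\ge I\big)=o(\mu(V_I)).
\end{equation}

Assign to each symbol $i\ge1$ a point of $c_i$, and to the auxiliary symbols distinct points outside $B_{r_{j_0}}(z)$. Let $\Psi(x)$ be the point assigned to the zero coordinate of $\Phi(x)$. Distinct symbols have distinct points, so $\Psi$ is a Bernoulli generator.

For small $r$ let $I=I(r)$ be the least $i$ with $d_i<r$. The cells meeting $B_r(z)$ are exactly those with $i\ge I$. By \eqref{eq:sandwich}, $\mu(V_I)\le(1+o(1))\mu(B_r(z))$. If $x\ne z$ and $x\in B_r(z)\cup\Psi^{-1}B_r(z)$, then $\max(X,X'\circ\Phi)\ge I$ at $x$. So, outside the set in \eqref{eq:iso}, the points $x$ and $\Psi(x)$ lie in the same cell $c_i$ with $i\ge I$.

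By \eqref{eq:diam}, such a point $x$ is not in $E(\Psi)$, which proves the tangency. It also satisfies $d(x,\Psi(x))<r^{2D+4}$ when $r$ is small. Hence it can belong to $B_r(z)\triangle\Psi^{-1}B_r(z)$ only if it lies in the corona of Lemma \ref{lem:corona}. This proves \eqref{eq:balls}.

\subsubsection*{Proof that (3) implies (1)}

By Lemma \ref{lem:corona}, almost every $z$ is a density point of a set
\[\Lambda:=\{x:\mu(B_t(x))\le bt\text{ for all }t>0\}\]
with some integer $b\ge1$. Let $\Psi$ be as in (3). The $\Psi$-preimage of any finite partition is an independent partition, so its entropy is at most $h_\mu(f)$. Hence $\Psi$ is countably valued mod $0$, and $H(\Psi)\le h_\mu(f)<\infty$.

Let $\Lambda':=\Lambda\setminus E(\Psi)$ and $G_n:=\{x\ne z:\eps(d(x,z))\le e^{-n}\}$. Consider an atom $P=\{\Psi=w\}$. All points of $P\cap\Lambda'\cap G_n$ are within $e^{-n}$ of $w$, so this set has measure at most $3be^{-n}$. Therefore
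\[\sum_{n\ge1}\mu(P\cap\Lambda'\cap G_n)\le\sum_{n\ge1}\min\{\mu(P),3be^{-n}\}\le\mu(P)\Big(\log\frac{3b}{\mu(P)}+2\Big).\]
Summing over the atoms gives $\sum_n\mu(\Lambda'\cap G_n)\le H(\Psi)+C<\infty$.

Each $G_n$ is either empty or a punctured open or closed ball centred at $z$, and the radii tend to zero. The set $\Lambda'$ has density one at $z$. Hence $\sum_n\mu(G_n)<\infty$, which is equivalent to \eqref{eq:test}.

This completes the proof under Assumption \ref{ass}. That assumption is verified for SRB measures in Proposition \ref{prop:srb}.\qed

\subsubsection*{Proof of Corollary \ref{cor2}}

Take $z$ typical for both maps. The cells and the shift $\Omega'$ depend only on $\mu$, $\eps$, $z$ and the entropy. So we obtain isomorphisms $\Phi,\tilde\Phi$ of the two systems onto the same shift, both satisfying \eqref{eq:iso}. Put $\Theta:=\tilde\Phi^{-1}\circ\Phi$.

If $X(x)\ne X(\Theta x)$ and one of these numbers is at least $I$, then either $x$ lies in the set \eqref{eq:iso} for $\Phi$, or $\Theta x$ lies in the corresponding set for $\tilde\Phi$. Such points have measure $o(\mu(V_I))$. The tangency of $\Theta$ now follows exactly as it did for $\Psi$.\qed

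\section{Proof of Theorem \ref{thm2}}\label{sec:p2}

\subsection{The Space of Joinings}

By Ornstein's theorem, the two systems have finite independent generators $\alpha$ and $\alpha'$. The joinings form a compact convex metrizable space, in which convergence means convergence of the probabilities of finite $(\alpha,\alpha')$-blocks. Since the marginals are fixed, $\lambda\mapsto\lambda(B\times B')$ is continuous for all measurable sets $B,B'$. It follows that each $e_I$ is continuous and affine.

We use the residual form of Sinai's theorem \cite{BR,BKS}: \emph{given an aperiodic ergodic shift and a Bernoulli shift, with finite alphabets and equal entropies, the graphs of factor maps from the first onto the second form a dense $G_\delta$ subset of the space of ergodic joinings.}

\begin{lemma}[Density of isomorphisms]\label{lem:dense}
The graphs of isomorphisms are dense in the space of all joinings of $\Omega$ and $\Omega'$.
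\end{lemma}

\begin{proof}
The ergodic joinings form a $G_\delta$ set, hence a Baire space. Applying the quoted theorem in both directions shows that graphs of isomorphisms are dense in it.

Given an arbitrary joining $\lambda$, concatenate independent $(\alpha,\alpha')$-blocks of length $n$, each distributed as under $\lambda$, and average over the $n$ shifts. The result is ergodic. It is a joining because both marginal processes are i.i.d. It converges to $\lambda$ as $n\to\infty$.
\end{proof}

Such an approximation controls $e_I$ for only finitely many $I$. The next lemma restores the remaining scales, apart from one band.

\subsection{Restoring the Small Scales}

\begin{lemma}[Restoring the small scales]\label{lem:plant}
There are numbers $\vartheta_k\to0$ with the following property. Let $\lambda$ be a joining, let $\Phi:\Omega'\to\Omega$ be an isomorphism with graph $\lambda_\Phi$, and let $k\ge1$. Then there is a joining $\lambda^k$ such that
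\begin{enumerate}
\item $\lambda^k\{(x,y):\alpha(x)\ne\alpha(\Phi y)\}\le\vartheta_k$;
\item $e_I(\lambda^k)\le e_I(\lambda_\Phi)+\vartheta_k$ for all $I$;
\item $e_I(\lambda^k)=e_I(\lambda)$ for all $I\ge k$.
\end{enumerate}
The same holds, with the same $\vartheta_k$, when the two systems exchange roles.
\end{lemma}

\begin{proof}
Let $Z$ be the process generated by $X'1_{\{X'\ge k\}}$. Since $H(X')<\infty$, we have $H(Z_0)\to0$ as $k\to\infty$. Both $\lambda$ and $\lambda_\Phi$ induce joinings of $\Omega$ with $Z$. Apply Lemma \ref{lem:fd} to them, with $\xi:=(\alpha,X)$. We get a joining $(x_1,x_2,Z)$ with $\PP(\xi(x_1)\ne\xi(x_2))\le\vartheta_k$, where $\vartheta_k\to0$ does not depend on $\lambda$ or $\Phi$.

Put $y:=\Phi^{-1}x_2$. Then $Z$ is almost surely the process read from $y$. Let $\lambda^k$ be the law of $(x_1,y)$. The first two properties are immediate. For $I\ge k$, the event defining $e_I$ does not change when $X'$ is replaced by $Z_0$. The law of $(x_1,Z)$ is the one induced by $\lambda$, which gives the third property.

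Finally, take the larger of the two values of $\vartheta_k$ obtained for the two orders of the systems.
\end{proof}

\subsection{Conclusion of the Proof of Theorem \ref{thm2}}

Choose $1=k_1<k_2<\dots$ such that
\begin{equation}\label{eq:bands}
\vartheta_{k_{b+1}}\le P_{k_b}/b^2 .
\end{equation}
For $I\ge1$ let $b(I)$ be the number of its band, defined by $k_{b(I)}\le I<k_{b(I)+1}$. Put
\[\tau_I:=e_I(\lambda_0)+\frac{P_I}{b(I)},\qquad\mathcal J:=\{\lambda:e_I(\lambda)\le\tau_I\text{ for all }I\}.\]
Then $\tau_I=o(P_I)$. The set $\mathcal J$ is compact and convex, and it contains $\lambda_0$. It suffices to find the graph of an isomorphism in $\mathcal J$.

For $\varrho>0$ let $O_\varrho$ be the set of joinings $\lambda$ for which some measurable function $\psi$ on $\Omega'$ satisfies $\lambda\{(x,y):\alpha(x)\ne\psi(y)\}<\varrho$. This set is open. Define $O_\varrho'$ symmetrically.

\medskip\noindent\textbf{Claim:} $O_\varrho\cap\mathcal J$ is dense in $\mathcal J$.

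Take $\lambda\in\mathcal J$ and a neighbourhood of it. Replacing $\lambda$ by $(1-\eta)\lambda+\eta\lambda_0$ with a small $\eta>0$, we may assume that
\[e_I(\lambda)\le\tau_I-3s_I\quad\text{for all }I,\qquad\text{where }s_I:=\frac{\eta P_I}{3b(I)}.\]
We may also assume that the neighbourhood consists of the joinings whose probabilities of blocks of some length $n$ differ from those of $\lambda$ by less than some $2v>0$.

Choose $b_0\ge3/\eta$ so large that $2/b_0^2<\min\{\varrho,v/n\}$. The harmonic series diverges, so there are $b_1$ and weights $w_b\ge0$, $b_0\le b\le b_1$, with
\[\sum_bw_b=1,\qquad w_b\le\frac\eta{3b}.\]
Only now do we choose the isomorphism. By Lemma \ref{lem:dense} there is $\Phi$ such that the probabilities of $n$-blocks under $\lambda_\Phi$ are within $v$ of those under $\lambda$, and
\[e_I(\lambda_\Phi)\le e_I(\lambda)+s_I\quad\text{for all }I<k_{b_1}.\]
Using Lemma \ref{lem:plant}, define
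\[\tilde\lambda:=\sum_{b=b_0}^{b_1}w_b\,\lambda^{k_{b+1}} .\]
By \eqref{eq:bands} and the first property in that lemma,
\[\tilde\lambda\{\alpha(x)\ne\alpha(\Phi y)\}\le2/b_0^2 .\]
So $\tilde\lambda\in O_\varrho$, and $\tilde\lambda$ lies in the given neighbourhood.

It remains to check that $\tilde\lambda\in\mathcal J$. Fix $I$ and consider the term with index $b$.
\begin{enumerate}
\item If $b<b(I)$, then $I\ge k_{b+1}$ and $e_I(\lambda^{k_{b+1}})=e_I(\lambda)$.
\item If $b>b(I)$, then $I<k_b\le k_{b_1}$. Since $P_{k_b}/b^2\le P_I/(b_0b(I))\le s_I$, we get
\[e_I(\lambda^{k_{b+1}})\le e_I(\lambda_\Phi)+P_{k_b}/b^2\le e_I(\lambda)+2s_I .\]
\item If $b=b(I)$, we use the trivial bound $w_b\,e_I(\lambda^{k_{b+1}})\le w_bP_I\le s_I$.
\end{enumerate}
Adding up, $e_I(\tilde\lambda)\le e_I(\lambda)+3s_I\le\tau_I$. This proves the claim.

\medskip
By symmetry, $O_\varrho'\cap\mathcal J$ is dense in $\mathcal J$ too. By Baire's theorem, some $\lambda\in\mathcal J$ belongs to $O_{1/n}\cap O_{1/n}'$ for every $n$. Under this joining, $\alpha(x)$ is almost surely a function of $y$, and $\alpha'(y)$ is almost surely a function of $x$. Since $\lambda$ is invariant and $\alpha,\alpha'$ generate, $\lambda$ is the graph of an isomorphism.\qed

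\section{Applications}\label{sec:app}

In each case it is enough to check Assumption \ref{ass}.

\subsection{Hyperbolic SRB measures}

An ergodic measure is a hyperbolic SRB measure if it has no zero Lyapunov exponents, has a positive one, and has absolutely continuous conditional measures on unstable manifolds. The next proposition combines known results. For closely related statements see \cite{BO2} and, for surfaces, \cite{CLP}.

\begin{proposition}\label{prop:srb}
Every mixing hyperbolic SRB measure $\mu$ of a $C^2$ diffeomorphism $f$ of a closed manifold satisfies Assumption \ref{ass}.
\end{proposition}

\begin{proof}
The entropy is finite because $f$ is Lipschitz. The local unstable manifolds form a measurable family of discs of class $C^{1,1}$, and the conditional measures of $\mu$ on them are absolutely continuous. Slicing each disc along a coordinate direction gives the second part of the assumption.

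To construct the tower we use the coding of Sarig \cite{Sa2} and Ben Ovadia \cite{BO}. It provides a countable Markov shift $(\Sigma,\hat\sigma)$ and a H\"older map $\hat\pi:\Sigma\to\M$ with $\hat\pi\circ\hat\sigma=f\circ\hat\pi$, such that:
\begin{enumerate}
\item $\mu=\hat\pi_*\hat\mu$ for some ergodic $\hat\mu$, and $\hat\pi$ preserves the entropy of every invariant probability;
\item there is an invariant splitting $T_{\hat\pi(u)}\M=E^s(u)\oplus E^u(u)$, H\"older in $u\in\Sigma$, with $E^s$ exponentially contracted in the future and $E^u$ in the past.
\end{enumerate}
The potential $\varphi(u):=-\log|\det Df|_{E^u(u)}|$ is bounded and H\"older. By Ruelle's inequality, the entropy plus the integral of $\varphi$ is at most $0$ for every invariant probability on $\Sigma$. Equality holds for $\hat\mu$, by the entropy formula \cite{LS}. So $\hat\mu$ is an equilibrium measure on the irreducible component that carries it.

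After adding a bounded H\"older coboundary, $\varphi$ depends only on the future. By the theorem of Buzzi and Sarig \cite{BuS} (see also \cite{Sa1}), the conditional probability of $u_0$ given $u_1,u_2,\dots$ is then $e^{\varphi^*(u)}$. Here $\varphi^*$ is finite, and it changes by at most $C\theta^n$ when $u_0,\dots,u_n$ are fixed, $n\ge1$, for some $\theta\in(0,1)$.

Fix a symbol of positive measure. Let $\mathcal A$ be the set of first return loops at this symbol, and let $R$ be the length of a loop. The induced measure $\mathbf m$ is ergodic, and $\bar R<\infty$ by Kac's formula. The resulting tower is isomorphic to $(\Sigma,\hat\mu)$, and $\hat\pi$ defines $\pi$. The contraction property follows from the H\"older continuity of $\hat\pi$, after increasing $\theta$ if necessary. Finally, $\log g(a|\cdot)$ is the sum of $\varphi^*$ along the loop $a$. Summing a geometric series gives the bounded distortion.
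\end{proof}

\begin{corollary}
Theorem \ref{thm1} and Corollary \ref{cor1} hold for every mixing hyperbolic SRB measure of a $C^2$ diffeomorphism, however slowly it mixes. Any two mixing, completely hyperbolic $C^2$ diffeomorphisms that preserve the same volume $\mu$ and have equal entropies are isomorphic by a map $\Theta$ with
\[d(\Theta x,x)\le\exp(-d(x,z)^{-a})\]
outside a set of density zero at $z$. Here $0<a<D$ is arbitrary, and $z$ can be almost any point.
\end{corollary}

\subsection{Axiom A and H\'enon attractors}

The SRB measure of a mixing $C^2$ Axiom A attractor is covered by Proposition \ref{prop:srb}. The same is true of the mixing SRB measures of H\'enon attractors with Benedicks--Carleson parameters \cite{BY}. To see this, extend the map from a large disc to a diffeomorphism of the sphere.

\begin{corollary}
For these attractors, at almost every point there is a Bernoulli generator tangent to the identity with gauge $\exp(-r^{-a})$ if $a<\dim_H\mu$. There is none if $a>\dim_H\mu$.
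\end{corollary}

\subsection{Billiards}

The collision map of a planar billiard preserves $d\mu=\mathrm{const}\cdot\cos\varphi\,ds\,d\varphi$. So the second part of Assumption \ref{ass} holds, and $\mu(B_r(z))\asymp r^2$ at interior points.

Dispersing billiards on the torus with disjoint smooth scatterers, with finite or infinite horizon, are mixing and have finite entropy. They carry the Young structures constructed in \cite{Y1,Ch}. Take the elements of the return partition as letters, and pass to the natural extension. Young's contraction and distortion estimates then give the two properties in Definition \ref{def:tower}. The same applies to slowly mixing billiards whose towers satisfy the hypotheses of \cite{MV}, such as the Bunimovich flowers treated there.

\begin{corollary}
For these billiards, at almost every point of the phase space there is a Bernoulli generator tangent to the identity with gauge $\exp(-r^{-a})$ if and only if $a<2$.
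\end{corollary}

\end{document}
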